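\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H^2}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ii}{\mathrm i}
\newcommand{\topic}[1]{\medskip\noindent{\bf #1}\par\smallskip}

\title{Grafting and components of spaces of Anosov representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
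\maketitle

\begin{abstract}
We show that for every closed surface of genus at least two and every $d\geq 3$, the space of Borel Anosov representations of its fundamental group into $\SL_d(\C)$ has infinitely many connected components, even modulo the mapping class group. The examples are large real bending deformations of small complex perturbations of Fuchsian representations.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $S$ be a closed oriented surface of genus $g\geq2$ with fundamental group $\Gamma$. The convex cocompact representations of $\Gamma$ into $\PSL_2(\C)$ are the \emph{quasi-Fuchsian} representations. By a theorem of Bers \cite{Ber60}, their conjugacy classes form a product of two Teichm\"uller spaces. In particular this space is connected, and each of its points can be deformed within it to a Fuchsian representation.

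In higher rank, the role of convex cocompactness is taken by the \emph{Anosov} property of Labourie \cite{Lab06} and Guichard--Wienhard \cite{GW12}. For a nonempty set $\Theta\subset\{1,\dots,d-1\}$, let
\[\mathcal A_\Theta\subset{\rm Hom}(\Gamma,\SL_d(\C))\]
be the open set of representations which are $k$-Anosov for all $k\in\Theta$. For $\Theta=\{1,\dots,d-1\}$ these are the \emph{Borel Anosov} representations. The connected components of $\mathcal A_\Theta$ are the natural analogs of quasi-Fuchsian space. Those which contain a \emph{Fuchsian} representation, by which we mean the composition of a cocompact embedding $\Gamma\to\SL_2(\R)$ with a representation of $\SL_2(\R)$, were studied by Dumas--Sanders \cite{DS20} and by Alessandrini--Maloni--Tholozan--Wienhard \cite{AMTW}.

This article is about two basic questions which ask how much of Bers' theorem survives. Does $\mathcal A_\Theta$ have only finitely many components? Does every component contain a Fuchsian representation? The ambient space ${\rm Hom}(\Gamma,\SL_d(\C))$ is connected \cite{Li93}, so the topology of the flat bundle gives no information. To our knowledge both questions were open for every $d\geq3$. Our main result answers them in the negative.

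\begin{maintheorem}\label{A}
Let $d\geq3$ and assume that $\Theta$ contains an integer $k\neq d/2$. Then $\mathcal A_\Theta$ has infinitely many connected components, and these form infinitely many orbits under the mapping class group. All but finitely many of the orbits we exhibit consist of components which contain no representation conjugate into $\SL_d(\R)$, and hence no Fuchsian representation.
\end{maintheorem}

The theorem applies in every genus, and it covers both Borel Anosov and projective Anosov representations. The components are distinguished as follows. The boundary maps of a $k$-Anosov representation $\rho$ assign a nonzero complex number, the \emph{triple ratio}, to any three distinct points of $\partial\Gamma$. This gives a map $T^1S\to\C^*$. Its homotopy class is an element
\[w_k(\rho)\in H^1(S;\Z)={\rm Hom}(\Gamma,\Z),\]
which we call the \emph{winding class}. It is locally constant in $\rho$ and vanishes for real representations. Theorem~\ref{A} follows from the fact that the winding class is subject to no restriction.

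\begin{maintheorem}\label{B}
For every $d\geq3$ and every $\alpha\in H^1(S;\Z)$ there is a Borel Anosov representation $\rho:\Gamma\to\SL_d(\C)$ with $w_k(\rho)=\alpha$ for all $1\leq k<d/2$.
\end{maintheorem}

For $d=3$ the new components avoid every proper algebraic subgroup.

\begin{maincorollary}\label{C}
Infinitely many components of the space of Anosov representations $\Gamma\to\SL_3(\C)$ consist entirely of representations which are Zariski dense in $\SL_3(\C)$, viewed as a real algebraic group.
\end{maincorollary}

The phenomenon also occurs in split real groups.

\begin{maincorollary}\label{D}
For every $N\geq6$, the space of $2$-Anosov representations $\Gamma\to\SL_N(\R)$ has infinitely many connected components.
\end{maincorollary}

Disconnected spaces of Anosov surface group representations were known for some real groups. Gromov--Lawson--Thurston \cite{GLT88} found convex cocompact surface groups acting on $\mathbb H^4$ which cannot be deformed to Fuchsian ones. Guichard--Wienhard \cite{GW10} attached characteristic classes on $T^1S$ to an Anosov representation and used them to separate the finitely many components of maximal representations. The winding class is an invariant of the same kind. Barbot \cite{Bar10} studied non-Hitchin Anosov representations into $\SL_3(\R)$ and raised the problem of their connectedness. Our method needs complex eigenvalues and does not touch his problem. It also says nothing about the case $\Theta=\{d/2\}$.

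The proof rests on an idea of Blayac--Hamenst\"adt--Marty \cite{BHM25}. They follow a bending deformation of a Fuchsian representation into $\PSL_d(\R)$ along \emph{admissible paths}, which alternate between hyperbolic segments and segments in flats. The holonomy along such a path is an alternating product of totally positive matrices and positive diagonal matrices. No cancellation can occur in this product, and their estimates are therefore independent of the size of the bending.

We use this independence to combine two deformations of reciprocal sizes. First we perturb a Fuchsian representation so that one eigenvalue of a simple closed curve acquires an argument of order $1/R$. Then we bend along this curve by a real diagonal matrix of order $R$. The perturbation is negligible on hyperbolic segments of bounded length, but on flat segments of length comparable to $R$ it accumulates a definite phase. The diagonal factors of the holonomy are then far from positive. However, a phase can cause cancellation only between entries of comparable modulus, and we arrange that the accumulated phase is a multiple of $2\pi$ whenever this happens. The argument of \cite{BHM25} then goes through with complex cones in place of real ones. Between two such moments the phase makes a prescribed number of full turns, and the triple ratio records this number.

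Several other ingredients are borrowed. Bending goes back to Thurston and Johnson--Millson \cite{JM87}, and triple ratios of flags are those of Fock--Goncharov \cite{FG06}. Complex cones as a substitute for positivity are due to Rugh \cite{Rug10}, and the contraction argument we use is that of Earle--Hamilton \cite{EH70}. That a large twist can amplify a small complex length is familiar from Kleinian groups \cite{KT90}. Complex bending of Hitchin representations is studied in \cite{MMMZ,BG26}, and Luo--Yu \cite{LY26} recently used large twists of Hitchin pieces to construct non-Hitchin Anosov surface subgroups of lattices.

\vspace{10pt}
\noindent{\bf Organization of the article and outline of the proofs.}
Section~\ref{sec:prelim} recalls Anosov representations and defines the winding class. Section~\ref{sec:graft} constructs the representations and computes their holonomy along admissible paths. Section~\ref{sec:cones} contains a contraction lemma for complex matrices close to positive ones. In Section~\ref{sec:positivity} we show that this lemma applies along all admissible paths, which yields the Anosov property and locates the limit flags. In Section~\ref{sec:winding} we compute the winding class and deduce the results stated above.

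\section{Anosov representations and triple ratios}\label{sec:prelim}

This section fixes notation and states the known results we use. We choose a hyperbolic metric on $S$ and a lift of its holonomy, so that $\Gamma\subset\SL_2(\R)$. We use the upper half-plane model, with $\partial\Gamma=\partial\HH=\R\cup\{\infty\}$.

\topic{Exterior powers}
Let $e_1,\dots,e_d$ be the standard basis of $\C^d$. The vectors $e_I$, for $I\subset\{1,\dots,d\}$ with $|I|=j$, form an orthonormal basis of $\Lambda^j\C^d$, and we write $v=\sum v_Ie_I$. Put $[j]=\{1,\dots,j\}$. We identify a $j$-dimensional subspace with the corresponding point of $\mathbb P(\Lambda^j\C^d)$, and we write $Av$ for $(\Lambda^jA)v$. For a diagonal matrix $D$, the product of the entries indexed by $I$ is denoted by $D_I$. The singular values of a matrix are $\mu_1\geq\mu_2\geq\cdots$. They satisfy
\[\frac{\mu_2}{\mu_1}(\Lambda^jA)=\frac{\mu_{j+1}}{\mu_j}(A).\]

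\topic{Anosov representations}
By \cite{KLP18,BPS19}, we may take the following as a definition. A representation $\rho$ of $\Gamma$ into $\SL_d(\C)$ or $\SL_d(\R)$ is \emph{$k$-Anosov} if there are $C,\kappa>0$ such that
\[\frac{\mu_{k+1}}{\mu_k}(\rho(\gamma))\leq Ce^{-\kappa|\gamma|}\quad\text{for all }\gamma\in\Gamma,\]
where $|\gamma|$ is the word length. It is then also $(d-k)$-Anosov.

\begin{fact}[\cite{Lab06,GW12,BPS19}]\label{fact}
A $k$-Anosov representation $\rho$ has continuous equivariant maps $\xi^j$, for $j=k$ and $j=d-k$, from $\partial\HH$ to the Grassmannian of $j$-planes, with the following properties.
\begin{enumerate}
\item If $x\neq y$, then $\xi^k(x)$ and $\xi^{d-k}(y)$ are complementary.
\item If $\gamma_N\to x\in\partial\HH$, then every limit point of $\Lambda^j\rho(\gamma_N)/\|\Lambda^j\rho(\gamma_N)\|$ has rank one and image $\xi^j(x)$.
\item The $k$-Anosov representations form an open set, on which $\xi^j$ depends continuously on $\rho$ for the uniform topology.
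\end{enumerate}
\end{fact}

\topic{The winding class}
Let $\rho:\Gamma\to\SL_d(\C)$ be $k$-Anosov. Choose vectors representing the subspaces $\xi^j(x)$ and put $\Delta(x,y)=\xi^k(x)\wedge\xi^{d-k}(y)\in\Lambda^d\C^d=\C$. For distinct points $x_1,x_2,x_3$ the \emph{triple ratio} is
\[T_k(x_1,x_2,x_3)=\frac{\Delta(x_1,x_2)\,\Delta(x_2,x_3)\,\Delta(x_3,x_1)}{\Delta(x_2,x_1)\,\Delta(x_3,x_2)\,\Delta(x_1,x_3)}\in\C^*.\]
It does not depend on the chosen vectors. It is unchanged by a cyclic permutation of the points, and by applying an element of $\PGL_d(\C)$ to all six subspaces.

Let $X$ be the space of positively ordered triples in $\partial\HH$. The group $\PSL_2(\R)$ acts simply transitively on $X$, so $\Gamma\backslash X=T^1S$. The generator of $\pi_1(X)$ maps to the fiber class, which has finite order in $H_1(T^1S;\Z)$. Hence the $\Gamma$-invariant function $T_k$ has a continuous logarithm on $X$. We define $w_k(\rho)\in{\rm Hom}(\Gamma,\Z)$ by
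\[\log T_k(\gamma P)-\log T_k(P)=2\pi\ii\,w_k(\rho)(\gamma)\qquad(P\in X).\]
The left hand side does not depend on $P$ because $X$ is connected.

\begin{lemma}\label{lem:invariant}
\begin{enumerate}
\item The function $\log T_k$ is invariant under cyclic permutations.
\item The class $w_k(\rho)$ is locally constant in $\rho$, and it vanishes if $\rho$ is conjugate into $\SL_d(\R)$.
\item For an automorphism $\varphi$ of $\Gamma$ we have $w_k(\rho\circ\varphi)=\pm w_k(\rho)\circ\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cyclic permutation changes $\log T_k$ by a constant. It has order three, so the constant is zero.

If $\rho'$ is close to $\rho$, the quotient of their triple ratios is uniformly close to $1$ on the compact space $T^1S$, and so it has a $\Gamma$-invariant logarithm. If $\rho$ is real, then $T_k$ is real and the imaginary part of $\log T_k$ is constant.

Finally, the boundary maps of $\rho\circ\varphi$ are those of $\rho$ composed with the homeomorphism of $\partial\HH$ induced by $\varphi$, and reversing the order of a triple inverts $T_k$.
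\end{proof}

\topic{The irreducible representation}
Consider the matrices
\[a_s=\begin{pmatrix}e^{s/2}&0\\0&e^{-s/2}\end{pmatrix},\qquad
a'_t=\begin{pmatrix}\cosh\frac t2&\sinh\frac t2\\ \sinh\frac t2&\cosh\frac t2\end{pmatrix},\qquad
r=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.\]
The group $a_s$ translates along the imaginary axis towards $\infty$, the group $a'_t$ translates along the unit half-circle towards $1$, and $ra_s=a_{-s}r$.

Let $\tau:\SL_2(\R)\to\SL_d(\R)$ be the action on homogeneous polynomials of degree $d-1$ in two variables, written in the monomial basis. Then
\[\tau(a_s)=\exp(su),\quad u={\rm diag}\left(\tfrac{d+1}2-p\right)_{1\leq p\leq d},\qquad\tau(r)e_p=(-1)^{p-1}e_{d+1-p}.\]
If $h$ has positive entries, then $\tau(h)$ is \emph{totally positive}, that is, all matrices $\Lambda^j\tau(h)$ have positive entries (see \cite{FG06} and Section~4 of \cite{BHM25}). This applies to $h=a'_t$ for $t>0$.

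The boundary maps of $\tau|_\Gamma$ are given by $\xi_0^j(h\cdot\infty)=[\tau(h)e_{[j]}]$ for $h\in\SL_2(\R)$. Thus $\xi_0^j(y)$ is represented by a vector with positive coordinates if $0<y<\infty$, and by the image of such a vector under $\tau(r)$ if $-\infty<y<0$.

For $I\subset\{1,\dots,d\}$ put $I^*=\{d+1-p:p\notin I\}$. For $v\in\Lambda^j\C^d$ and $v'\in\Lambda^{d-j}\C^d$ we have
\begin{equation}\label{eq:pairing}
v\wedge\tau(r)v'=\pm\sum_{|I|=j}v_I\,v'_{I^*},
\end{equation}
with a sign depending only on $d$ and $j$. Indeed, up to such a sign, $e_I\wedge e_{I^c}$ equals $\epsilon_I=(-1)^{\sum_{p\in I}p}$ and $\tau(r)e_{I^*}$ equals $\epsilon_Ie_{I^c}$.

\section{Complex grafting representations}\label{sec:graft}

In this section we construct the representations of Theorem~\ref{B} and describe their holonomy along admissible paths. We fix $d\geq3$, an integer $n$, and an oriented nonseparating simple closed geodesic of length $\ell$ in $S$. The construction depends on a large parameter $R$, and $o(1)$ always refers to $R\to\infty$.

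After a conjugation, the geodesic is represented by $c=\pm a_\ell\in\Gamma$. Its axis $L_0$ is the imaginary axis, oriented upwards. The $\Gamma$-translates of $L_0$ are called \emph{lifts}, and the components of the complement of their union are called \emph{pieces}. Let $U$ be the piece adjacent to $L_0$ on the right and $U^-$ the piece adjacent on the left.

\subsection{A small complex perturbation}

Put $m=\lceil d/2\rceil$. Let $z$ and $\eta$ be the trace-free real diagonal matrices whose entries are, up to additive constants,
\[z_p=R\max(p-m,0),\qquad \eta_p=\begin{cases}2\pi n/R&\text{if }p=m,\\0&\text{otherwise.}\end{cases}\]
We set
\[E(s)=\exp\big(s(u+\ii\eta)\big),\qquad D(s)=e^zE(s).\]

\begin{lemma}
For large $R$ there are representations $\rho'=\rho'_R:\Gamma\to\SL_d(\C)$ which converge to $\tau|_\Gamma$ as $R\to\infty$ and satisfy $\rho'(c)=\tau(c)\exp(\ii\ell\eta)$.
\end{lemma}

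\begin{proof}
Choose a presentation $\Gamma=\langle c_1,b_1,\dots,c_g,b_g\mid\prod[c_i,b_i]\rangle$ with $c_1=c$. The pair $\tau(c_2),\tau(b_2)$ acts irreducibly on $\C^d$, so it has finite centralizer in $\SL_d(\C)$. The commutator map $\SL_d(\C)^2\to\SL_d(\C)$ is a submersion at such a pair \cite{Gol84}. Define $\rho'(c)$ as prescribed, and put $\rho'=\tau$ on the generators other than $c_1,c_2,b_2$. Since $\eta\to0$, the implicit function theorem provides values of $\rho'(c_2)$ and $\rho'(b_2)$, converging to $\tau(c_2)$ and $\tau(b_2)$, for which the relation holds.
\end{proof}

\subsection{A large real bending}

For a lift $L=\gamma L_0$ put $Z_L=\rho'(\gamma)e^z\rho'(\gamma)^{-1}$. This is well defined because $\rho'(c)$ is diagonal. For a piece $V$, let $L_1,\dots,L_q$ be the lifts crossed in this order by a geodesic segment from $U$ to $V$, and put
\[Z_V=Z_{L_1}^{\epsilon_1}\cdots Z_{L_q}^{\epsilon_q},\]
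where $\epsilon_i=1$ if $L_i$ is crossed from left to right and $\epsilon_i=-1$ otherwise. Then $Z_{V'}=Z_VZ_L$ whenever $V$ and $V'$ are adjacent to $L$ on the left and on the right, respectively. It follows that $Z_{\gamma V}=Z_{\gamma U}\,\rho'(\gamma)Z_V\rho'(\gamma)^{-1}$.

\begin{definition}
The \emph{complex grafting representation} $\rho=\rho_R:\Gamma\to\SL_d(\C)$ is given by $\rho(\gamma)=Z_{\gamma U}\,\rho'(\gamma)$.
\end{definition}

The preceding identity reads $Z_{\gamma V}\rho'(\gamma)=\rho(\gamma)Z_V$, and it shows that $\rho$ is a homomorphism. On the stabilizer $\Gamma_U$ of $U$ we have $\rho=\rho'$.

From now on matrices are considered up to nonzero scalars, unless we specify a representative. We call an element $g\in\PSL_2(\R)$ a \emph{frame} based at $g\cdot\ii\in\HH$.

\begin{lemma}\label{lem:frames}
There are maps $\Phi=\Phi_R:\PSL_2(\R)\to\PGL_d(\C)$ with the following properties.
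\begin{enumerate}
\item $\Phi(\gamma g)=\rho'(\gamma)\Phi(g)$ for all $\gamma\in\Gamma$.
\item $\Phi(a_s)=E(s)$ and $\Phi(a_sr)=E(s)\tau(r)$ for all $s\in\R$.
\item $\Phi\to\tau$ uniformly on compact sets. Moreover $\Phi(g)^{-1}\Phi(gh)\to\tau(h)$, uniformly for all $g$ and for $h$ in a compact set.
\end{enumerate}
\end{lemma}

\begin{proof}
The frames $a_s$ and $a_sr$ with $0\leq s<\ell$ lie in distinct $\Gamma$-orbits. Extend them to a relatively compact set $F$ of orbit representatives. Define $\Phi$ on these frames by (2), put $\Phi=\tau$ on the rest of $F$, and extend by (1). Property (2) holds for all $s$ because $\rho'(c)=E(\ell)$ in $\PGL_d(\C)$.

We have $\Phi\to\tau$ uniformly on $F$, and hence on compact sets. If $g=\gamma f$ and $gh=\gamma\delta f'$ with $f,f'\in F$, then $\delta=fhf'^{-1}$ lies in a finite subset of $\Gamma$, and $\Phi(g)^{-1}\Phi(gh)=\Phi(f)^{-1}\rho'(\delta)\Phi(f')$. This proves (3).
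\end{proof}

The map $\Phi$ need not be continuous. For a frame $g$ based in the closure of a piece $V$ we put $\Psi_V(g)=Z_V\Phi(g)$. Then
\begin{equation}\label{eq:equiv}
\Psi_{\gamma V}(\gamma g)=\rho(\gamma)\Psi_V(g)\quad\text{for all }\gamma\in\Gamma.
\end{equation}

\subsection{Admissible paths}

Fix a point $o\in U$. Choose $\omega>0$ such that $2\omega$ is smaller than the systole of $S$, the distance between any two distinct lifts, and the distance from $o$ to any lift. The following notion is taken from \cite{BHM25}.

\begin{definition}
An \emph{admissible path} is a continuous path of frames which alternates between segments of two types.
\begin{itemize}
\item A \emph{hyperbolic segment} has the form $t\mapsto ga'_t$, with $t$ increasing through an interval of length at least $2\omega$. Its interior is based in a single piece.
\item A \emph{flat segment} runs from $g$ to $ga_s$ along the orbit of the diagonal group, where $s\in\R$ and $g$ has the form $\gamma a_{s_0}$ or $\gamma a_{s_0}r$ with $\gamma\in\Gamma$. We call $s$ its \emph{parameter}.
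\end{itemize}
The path begins with a hyperbolic segment, and it ends with one if it is finite. An \emph{admissible ray} to $y\in\partial\HH$ is an infinite admissible path whose base points converge to $y$.
\end{definition}

In $\HH$, an admissible path meets a lift orthogonally, slides along it, and leaves it orthogonally on the other side. It crosses from left to right if its frames along the lift have the form $\gamma a_s$, and from right to left if they have the form $\gamma a_sr$.

\begin{lemma}\label{lem:paths}
\begin{enumerate}
\item For every $\gamma\neq1$ there is an admissible path from a frame based at $o$ to a frame based at $\gamma o$.
\item For every $y\in\partial\HH$ there is an admissible ray to $y$ starting at a frame based at $o$.
\item For every $y\in\R\setminus\{0\}$ there is an admissible ray to $y$ which starts at $a_{s(y)}$ if $y>0$ and at $a_{s(y)}r$ if $y<0$. Here $s(y)-\log|y|$ is bounded independently of $y$.
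\end{enumerate}
\end{lemma}

\begin{proof}
List the lifts which separate the starting point, or $L_0$ in case (3), from the target. Join each object in the resulting sequence to the next one by the perpendicular segment or ray between them, and connect the feet of these perpendiculars along the lifts. If no lift intervenes in (1) or (2), use the geodesic. The perpendiculars lie in pieces because pieces are convex, and their lengths are at least $2\omega$. If there are infinitely many lifts in the list, then the half-planes they bound shrink to $y$, so the base points converge to $y$.

In (3) assume $y>0$, the other case being symmetric. If no lift separates $L_0$ from $y$, then $s(y)=\log y$. Otherwise the first such lift has endpoints $y_1<y<y_2$, and $s(y)=\log\sqrt{y_1y_2}$. The ratio $y_2/y_1$ is bounded because this lift has distance at least $2\omega$ from $L_0$.
\end{proof}

For a frame $g$ on a hyperbolic segment, endpoints included, we write $\Psi(g)=\Psi_V(g)$, where $V$ is the piece containing the interior of the segment. The \emph{holonomy} from $g$ to a later frame $g'$ is $\Psi(g)^{-1}\Psi(g')$.

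\begin{lemma}\label{lem:holonomy}
The holonomy from $g$ to $ga'_t$ within a hyperbolic segment is $\Phi(g)^{-1}\Phi(ga'_t)$. The holonomy across a flat segment with parameter $s$ is $D(s)$ if the lift is crossed from left to right, and $D^*(s):=\tau(r)^{-1}D(s)^{-1}\tau(r)$ otherwise.
\end{lemma}

\begin{proof}
The first claim is clear. For the second, let $V$ be the piece before the crossing and let $\gamma L_0$ be the lift. Put $M=Z_V\rho'(\gamma)$. For a crossing from left to right, the values of $\Psi$ at the two ends are $ME(s_0)$ and $Me^zE(s_0+s)$. For a crossing from right to left they are $ME(s_0)\tau(r)$ and $Me^{-z}E(s_0-s)\tau(r)$.
\end{proof}

\section{A contraction lemma for complex cones}\label{sec:cones}

The goal of this section is to show that products of complex matrices close to a compact family of positive matrices behave like products of positive matrices. The argument is classical, see \cite{EH70,Rug10}, and we include it in the form we need.

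Fix $\theta=1/100$ for the rest of the article. For $M\geq2$ let
\[\Omega=\{[v]\in\mathbb P(\C^M): v_I\neq0\text{ and }|\arg(v_I/v_J)|<\theta\text{ for all }I,J\}.\]
This set is open. If $[v]\in\overline\Omega$, then all coordinates of $v$ lie in a closed sector of angle $\theta$. Hence $\Omega$ is bounded in the affine chart $\sum v_I=1$.

\begin{lemma}\label{lem:cone}
Let $\mathcal K$ be a compact set of $M\times M$ matrices with positive entries. There are a compact neighborhood $\mathcal N$ of $\mathcal K$ in the space of complex matrices, a compact set $K\subset\Omega$ and constants $C,\delta,\kappa>0$ such that every product $A=A_1\cdots A_N$ of $N\geq1$ elements of $\mathcal N$ satisfies
\[A\overline\Omega\subset K,\qquad\mu_1(A)\geq\delta^N,\qquad\frac{\mu_2}{\mu_1}(A)\leq Ce^{-\kappa N}.\]
\end{lemma}

\begin{proof}
Let $B\in\mathcal K$ and let $v\neq0$ have coordinates in a closed sector of angle $\theta$. The coordinates of $Bv$ are nonzero and lie in the same sector. If one of them lies on a boundary ray, then so do all coordinates of $v$, and hence all coordinates of $Bv$. In either case $[Bv]\in\Omega$. By compactness there are $\mathcal N$, $K$ and $\delta$ such that $[Bv]\in K$ and $\|Bv\|\geq\delta\|v\|$ for all $B\in\mathcal N$ and $[v]\in\overline\Omega$. This gives the first two claims.

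Work in the affine chart. For a tangent vector $w$ at $x\in\Omega$, let $|w|_x$ be the supremum of $|dh_x(w)|$ over all holomorphic maps $h$ from $\Omega$ to the unit disk. Holomorphic self-maps of $\Omega$ do not increase this norm. On $K$ it is uniformly comparable to the Fubini--Study norm, by boundedness of $\Omega$ and the Cauchy estimates. Choose $\beta>0$ with $\beta\,{\rm diam}(\Omega)<{\rm dist}(K,\partial\Omega)$. If $f:\Omega\to K$ is holomorphic and $x\in\Omega$, then $y\mapsto f(y)+\beta(f(y)-f(x))$ maps $\Omega$ to itself. Differentiating at $x$ gives
\[|df_x(w)|_{f(x)}\leq(1+\beta)^{-1}|w|_x.\]
Therefore the derivative of the projective map $A$ at a point $[v]\in K$ has Fubini--Study norm at most $C(1+\beta)^{-N}$.

For $\|v\|=1$ this norm equals $\|PA\|/\|Av\|$, where $P$ is the orthogonal projection with kernel $\C Av$. Since $A-PA$ has rank one, we have $\|PA\|\geq\mu_2(A)$. Also $\|Av\|\leq\mu_1(A)$. The third claim follows.
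\end{proof}

\section{Positivity along admissible paths}\label{sec:positivity}

This section shows that Lemma~\ref{lem:cone} applies to the holonomy of every admissible path once $R$ is large. We deduce that $\rho$ is Borel Anosov and obtain information on its boundary maps.

\subsection{Phases along flat segments}

Write $s=R\sigma$. We represent $D(s)$ by the diagonal matrix whose $m$-th entry is $e^{2\pi\ii n\sigma}$ and whose $p$-th entry, for $p\neq m$, is $e^{Rf_p(\sigma)}$, where
\[f_p(\sigma)=\begin{cases}(m-p)\,\sigma&\text{if }p\leq m,\\(p-m)(1-\sigma)&\text{if }p\geq m.\end{cases}\]
Only the $m$-th entry can fail to be positive. Its modulus agrees with that of another entry only for $\sigma\in\{0,1\}$, and at these times it equals $1$. This is the reason for our choice of $z$ and $\eta$.

For $\sigma\notin\{0,1\}$, the number of indices $p$ with $f_p(\sigma)>0$ is
\begin{equation}\label{eq:count}
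d-m\ \text{ if }\sigma<0,\qquad d-1\ \text{ if }0<\sigma<1,\qquad m-1\ \text{ if }\sigma>1.
\end{equation}
Put $\nu_j(\sigma)=1$ if this number is smaller than $j$, and $\nu_j(\sigma)=0$ otherwise. For $\sigma\in\{0,1\}$ put $\nu_j(\sigma)=0$.

\begin{lemma}\label{lem:phases}
Let $1\leq j\leq d-1$ and $D=D(R\sigma)$. Uniformly in $\sigma\in\R$ and $|I|=j$,
\[\frac{D_I}{\max_{|J|=j}|D_J|}=e^{2\pi\ii n\sigma\nu_j(\sigma)}\,\frac{|D_I|}{\max_{|J|=j}|D_J|}+o(1).\]
Moreover $\frac{\mu_{j+1}}{\mu_j}(D(s))\leq e^{R-|s|}$ for all $s\in\R$.
\end{lemma}

\begin{proof}
If $\sigma$ is within $R^{-1/2}$ of $0$ or $1$, then $e^{2\pi\ii n\sigma}=1+o(1)$ and the first claim is clear. Otherwise $|f_p(\sigma)|\geq R^{-1/2}$ for all $p\neq m$. The formula holds without error if $m\in I$ and $\nu_j=1$, or if $m\notin I$ and $\nu_j=0$.

If $m\notin I$ and $\nu_j=1$, then $I$ contains an index $p$ with $f_p(\sigma)<0$, and we replace $p$ by $m$. If $m\in I$ and $\nu_j=0$, then $I$ misses an index $p$ with $f_p(\sigma)>0$, and we replace $m$ by $p$. In both cases $|D_I|$ increases by a factor of at least $e^{\sqrt R}$. So both fractions in the formula have modulus at most $e^{-\sqrt R}$.

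Each difference $f_p-f_{p+1}$ equals $\sigma$ or $\sigma-1$. This gives the second claim for $s\geq R$ and for $s\leq0$. For $0\leq s\leq R$ it is trivial.
\end{proof}

The matrix $D^*(s)$ is diagonal as well, and $D^*(s)_I=D(s)_{I^*}/\det D(s)$. Thus the lemma, applied to $j$ and to $d-j$, has the following consequence for either of the matrices $H=D(s)$ and $H=D^*(s)$.
\begin{itemize}
\item[$(*)$] The matrix $\Lambda^jH$ has a representative of norm one which differs by $o(1)$, uniformly in $s$, from a nonnegative diagonal matrix of norm one. Its second singular value is at most $e^{R-|s|}$.
\end{itemize}

\subsection{The Anosov property}

For $1\leq j\leq d-1$, let $\mathcal K_j$ be the set of all matrices
\[\Lambda^j\tau(a'_t)\qquad\text{and}\qquad\Lambda^j\tau(a'_t)\cdot Q\cdot\Lambda^j\tau(a'_{t'}),\]
where $t,t'\in[\omega,2\omega]$ and $Q$ is nonnegative diagonal of norm one. By total positivity this is a compact set of matrices with positive entries. Let $\mathcal N_j$ and $K_j\subset\Omega_j\subset\mathbb P(\Lambda^j\C^d)$ be given by Lemma~\ref{lem:cone}. None of these sets depends on $R$.

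Cut each hyperbolic segment of an admissible path into at least two steps with lengths in $[\omega,2\omega]$. Group each flat segment together with the step before it and the step after it. We call these groups, as well as the remaining steps, the \emph{blocks} of the path. The parameter of a block is that of its flat segment, or $0$ if it has none.

\begin{lemma}\label{lem:blocks}
There is $C_0>0$ such that for all large $R$ and all $j$, the $j$-th exterior power of the holonomy of any block with parameter $s$ has a representative $A\in\mathcal N_j$ with $\mu_1(A)\mu_2(A)\leq C_0e^{R-|s|}$.
\end{lemma}

\begin{proof}
By Lemmas~\ref{lem:frames} and~\ref{lem:holonomy}, the holonomy of a step of length $t$ is $\tau(a'_t)+o(1)$, uniformly over all steps. Combined with $(*)$, this gives a representative at distance $o(1)$ from $\mathcal K_j$. The second claim follows from $(*)$ because $\mu_1\mu_2=\|\Lambda^2\,\cdot\,\|$ is submultiplicative.
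\end{proof}

\begin{proposition}\label{prop:anosov}
For all large $R$, the representation $\rho$ is Borel Anosov.
\end{proposition}

\begin{proof}
Fix $j$ and a number $R$ for which Lemma~\ref{lem:blocks} holds. In this proof constants may depend on $R$. Let $\gamma\neq1$ and take an admissible path from a frame $g_0$ to a frame $\gamma g_1$, where $g_0$ and $g_1$ are based at $o$. Let $N$ be the number of its blocks and $\Sigma$ the sum of the absolute values of their parameters. Then
\[d_{\HH}(o,\gamma o)\leq4\omega N+\Sigma.\]
By \eqref{eq:equiv}, the holonomy of the path is $H=\Phi(g_0)^{-1}\rho(\gamma)\Phi(g_1)$, and the two outer factors lie in a compact subset of $\PGL_d(\C)$. So it suffices to estimate $q=\frac{\mu_{j+1}}{\mu_j}(H)$.

Represent $\Lambda^jH$ by the product $A=A_1\cdots A_N$ of the matrices from Lemma~\ref{lem:blocks}. Lemma~\ref{lem:cone} gives $q\leq Ce^{-\kappa N}$. It also gives $\mu_1(A)\geq\delta^N$, and therefore
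\[q=\frac{\mu_1(A)\mu_2(A)}{\mu_1(A)^2}\leq\delta^{-2N}\prod_{i=1}^N\mu_1(A_i)\mu_2(A_i)\leq e^{C'N-\Sigma}\]
for some $C'>0$. Choose $\epsilon\in(0,\frac12)$ with $\epsilon C'\leq\kappa/4$. Applying the first bound to $q^{1-\epsilon}$ and the second to $q^\epsilon$, we get
\[q\leq C^{1-\epsilon}\exp\left(-\tfrac\kappa4N-\epsilon\Sigma\right).\]
Hence $q$ decays exponentially in $d_{\HH}(o,\gamma o)$, which is comparable to $|\gamma|$.
\end{proof}

\subsection{The boundary maps}

From now on $R$ is large and $\xi^j$ denotes the boundary maps of $\rho$.

\begin{lemma}\label{lem:limit}
If an admissible ray to $y$ starts at the frame $g$, then $\Psi(g)^{-1}\xi^j(y)\in K_j$ for all $j$.
\end{lemma}

\begin{proof}
Let $g_N$ be the frame at the end of the $N$-th block, and choose $\gamma_N\in\Gamma$ such that the frames $\gamma_N^{-1}g_N$ stay in a compact set. Then $\gamma_N\to y$. A compact subset of $\HH$ meets the closures of only finitely many pieces. So by \eqref{eq:equiv} we have $\Psi(g_N)=\rho(\gamma_N)M_N$, where the $M_N$ stay in a compact subset of $\PGL_d(\C)$.

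Let $H_N=\Psi(g)^{-1}\Psi(g_N)$. By Fact~\ref{fact}, a subsequence of the normalized matrices $\Lambda^jH_N$ converges to a map of rank one with image $\Psi(g)^{-1}\xi^j(y)$. Since $\Omega_j$ is open, it contains a point $[v]$ outside the kernel of this map. Along the subsequence, $[H_Nv]$ converges to $\Psi(g)^{-1}\xi^j(y)$. All points $[H_Nv]$ lie in $K_j$ by Lemmas~\ref{lem:cone} and~\ref{lem:blocks}.
\end{proof}

Since $K_j$ is a compact subset of $\Omega_j$, there is $C_1\geq1$, independent of $R$, such that
\begin{equation}\label{eq:K}
C_1^{-1}\leq|v_I/v_J|\leq C_1\quad\text{and}\quad|\arg(v_I/v_J)|<\theta\qquad\text{for all }[v]\in K_j.
\end{equation}

\section{Topological control: the winding class}\label{sec:winding}

This section contains the proofs of the main results. Fix $1\leq k<d/2$ and write $T=T_k$ for the triple ratio of $\rho$. Note that
\begin{equation}\label{eq:km}
k<m\leq d-k.
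\end{equation}
We estimate the argument of $T$ on two families of triples and then follow it along a loop in $T^1S$.

\subsection{Crossing a lift}

Let $\chi:\R\to[0,1]$ be the function which equals $0$ on $(-\infty,0]$, the identity on $[0,1]$, and $1$ on $[1,\infty)$.

\begin{proposition}\label{prop:cross}
There is a sign $\epsilon_0=\pm1$ such that for all large $R$ and all real numbers $x<0<y$, the argument of
\[\epsilon_0\,T(0,y,x)\,\exp\Big(-2\pi\ii n\,\chi\big(R^{-1}\log|y/x|\big)\Big)\]
lies in $[-5\theta,5\theta]$.
\end{proposition}

\begin{proof}
We have $Z_U=1$ and $Z_{U^-}=e^{-z}$. By Lemmas~\ref{lem:paths}(3) and~\ref{lem:limit}, for each $j$ there are $[v^j],[\tilde v^j]\in K_j$ with
\[\xi^j(y)=[E(s(y))\,v^j],\qquad\xi^j(x)=[e^{-z}E(s(x))\,\tau(r)\,\tilde v^j].\]
The point $0$ is the repelling fixed point of $c$, and $\rho(c)=E(\ell)$ is diagonal with entries of decreasing modulus. Hence $\xi^j(0)=[\tau(r)e_{[j]}]$, and this subspace is fixed by all diagonal matrices.

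Apply $e^zE(-s(x))$ to the three flags. They become
\[[\tau(r)e_{[j]}],\qquad[Dv^j],\qquad[\tau(r)\tilde v^j],\]
where $D=D(R\sigma)$ and $\sigma=(s(y)-s(x))/R$. We compute the six factors of the triple ratio from \eqref{eq:pairing} and $\det\tau(r)=1$. This gives $T(0,y,x)=\epsilon_0\,Q_k/Q_{d-k}$, where $\epsilon_0$ depends only on $d$ and $k$, and
\[Q_j=\sum_{|I|=j}\frac{D_I}{D_{[j]}}\,\lambda_I,\qquad
\lambda_I=\frac{v^j_I}{v^j_{[j]}}\cdot\frac{\tilde v^{d-j}_{I^*}}{\tilde v^{d-j}_{\{j+1,\dots,d\}}}.\]
Here $Q_k$ is, up to sign, $\Delta(y,x)/(\Delta(y,0)\Delta(0,x))$, and $Q_{d-k}$ is, up to sign, $\Delta(x,y)/(\Delta(0,y)\Delta(x,0))$.

By \eqref{eq:K}, each $\lambda_I$ has argument in $(-2\theta,2\theta)$ and modulus in $[C_1^{-2},C_1^2]$. So the sum $\sum_I\lambda_I|D_I|/\max_J|D_J|$ has argument in $(-2\theta,2\theta)$ and modulus at least $C_1^{-2}\cos2\theta$. Lemma~\ref{lem:phases} now shows that modulo $2\pi$, and up to an error of at most $2\theta+o(1)$,
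\[\arg Q_j=2\pi n\sigma\,\nu_j(\sigma)-\arg D_{[j]}.\]

We evaluate this using \eqref{eq:count} and \eqref{eq:km}. For $j=k$ we have $\nu_k=0$ and $m\notin[k]$, so the right hand side vanishes. For $j=d-k$ we have $m\in[d-k]$, and $\nu_{d-k}(\sigma)$ equals $0$ on $[0,1]$ and $1$ elsewhere. So the right hand side equals $-2\pi n\chi(\sigma)$ modulo $2\pi$.

Finally, $\chi$ is Lipschitz and $\sigma=R^{-1}\log|y/x|+o(1)$ by Lemma~\ref{lem:paths}(3). All error terms are uniform in $x$ and $y$.
\end{proof}

\subsection{Moving inside a piece}

Since our geodesic is nonseparating, there are elements $b\in\Gamma$ with $bU^-=U$. Fix one of them. The lift $bL_0$ is different from $L_0$ and has $U$ on its left. So its endpoints $y_1=b\cdot0$ and $y_2=b\cdot\infty$ satisfy $0<y_1<y_2<\infty$.

The triple ratio of the Fuchsian boundary maps $\xi^j_0$ is constant on $X$. We denote its value by $T^0$.

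\begin{proposition}\label{prop:inside}
For all large $R$, depending on $b$, and all $y\in[y_2,\infty]$, the argument of $T(0,y_1,y)/T^0$ lies in $[-3\theta,3\theta]$.
\end{proposition}

\begin{proof}
The elements $c$ and $bcb^{-1}$ lie in $\Gamma_U$, where $\rho=\rho'$. Their repelling flags are therefore $\xi^j(0)=\xi^j_0(0)$ and $\xi^j(y_1)=\rho'(b)\xi_0^j(0)$. The second converges to $\xi_0^j(y_1)$ as $R\to\infty$.

Choose a closed interval $J\subset\partial\HH$ which contains $[y_2,\infty]$ in its interior and contains neither $0$ nor $y_1$. Let $t_0$ be a large number, independent of $R$. For $y\in[y_2,\infty]$ take an admissible ray from $o$ to $y$. Let $g$ be the final frame of its first hyperbolic segment if this segment has length at most $t_0+2\omega$, and the frame at time $t_0$ otherwise.

We claim that $g\cdot[0,\infty]\subset J$. In the first case, the interior of this arc is the component of $\partial\HH\setminus\partial_\infty U$ containing $y$. It lies in $[y_2,\infty]$ because $y_2$ and $\infty$ belong to $\partial_\infty U$. In the second case, the arc contains $y$, and its size as seen from $o$ tends to zero as $t_0\to\infty$. This proves the claim for a suitable $t_0$. Note that $g$ lies in a compact set of frames which depends neither on $y$ nor on $R$.

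Next we claim that $\Phi(g)^{-1}\xi^j(y)$ has distance $o(1)$ from $\overline\Omega_j$, uniformly in $y$. In the second case, the part of the ray after $g$ is admissible, and Lemma~\ref{lem:limit} applies. In the first case, Lemmas~\ref{lem:holonomy} and~\ref{lem:limit} show that the point has the form $[Hv]$, where $[v]\in K_j$ and $H=D(s)$ or $H=D^*(s)$. By $(*)$ and \eqref{eq:K} it has distance $o(1)$ from $[Qv]$ for some nonzero nonnegative diagonal matrix $Q$, and $[Qv]\in\overline\Omega_j$.

Suppose that the proposition fails along a sequence $R\to\infty$. Apply $\Phi(g)^{-1}$ to the three flags and pass to a subsequence. By Lemma~\ref{lem:frames}(3) and the two claims, the flags converge to
\[\xi_0^j(x_1),\qquad\xi_0^j(x_2),\qquad[v^j]\in\overline\Omega_j,\]
where $x_1,x_2$ are distinct negative real numbers and $(x_1,x_2,1)$ is positively ordered.

By \eqref{eq:pairing}, for a suitable choice of representatives, the pairing of $v^j$ with $\xi_0^{d-j}(x_i)$ is a linear combination of the coordinates of $v^j$ with positive coefficients. It is nonzero, and the quotient of the pairings for $i=1$ and $i=2$ has argument at most $\theta$ in absolute value. The triple ratio of the limit depends on $v^k$ and $v^{d-k}$ only through one such quotient each. When $[v^j]=\xi_0^j(1)$, both quotients are positive and the triple ratio equals $T^0$. Hence the argument of $T(0,y_1,y)/T^0$ converges to a number in $[-2\theta,2\theta]$, a contradiction.
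\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Let $\iota\in{\rm Hom}(\Gamma,\Z)$ be the algebraic intersection number with our closed geodesic, where crossings from left to right count positively. We show that $w_k(\rho)=-n\iota$ for all large $R$.

Let $b$ be as above, so that $\iota(b)=1$. The point $x_0=b^{-1}\cdot0$ is an endpoint of a lift which bounds $U^-$ and is different from $L_0$, so $x_0<0$. Consider the following path in $X$, along which one point moves at a time:
\[(0,\infty,x_0)\ \longrightarrow\ (0,y_1,x_0)\ \longrightarrow\ (0,y_1,\infty)\ \longrightarrow\ (0,y_1,y_2).\]
In the first stage the second point decreases from $+\infty$ to $y_1$. In the second stage the third point decreases from $x_0$ to $-\infty$. In the last stage the third point decreases from $+\infty$ to $y_2$.

During the first two stages, the continuous function $\chi(R^{-1}\log|y/x|)$ goes from $1$ to $0$. Proposition~\ref{prop:cross} extends by continuity to the two triples containing $\infty$. So the imaginary part of $\log T$ changes by $-2\pi n$, up to an error of at most $10\theta$. During the last stage it changes by at most $6\theta$, by Proposition~\ref{prop:inside}.

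The final triple is a cyclic permutation of $b\cdot(0,\infty,x_0)=(y_1,y_2,0)$. By Lemma~\ref{lem:invariant}(1), the total change is $2\pi\,w_k(\rho)(b)$. Since $16\theta<2\pi$, we conclude that $w_k(\rho)(b)=-n$.

The elements $b$ with $bU^-=U$ form a coset of $\Gamma_U$. This coset generates $\Gamma$, because $\Gamma$ is an HNN extension of $\Gamma_U$. Choose finitely many of these elements which generate $\Gamma$, and take $R$ large enough for all of them and for all $k<d/2$. Then $\rho$ is Borel Anosov by Proposition~\ref{prop:anosov}, and $w_k(\rho)=-n\iota$ for all $k<d/2$.

Every primitive class in $H^1(S;\Z)$ is dual to an oriented nonseparating simple closed geodesic. So every class has the form $-n\iota$ for a suitable geodesic and a suitable integer $n$. \qed

\subsection{Proof of Theorem~\ref{A}}

Replacing $k$ by $d-k$ if necessary, we may assume that $k<d/2$ and that all elements of $\mathcal A_\Theta$ are $k$-Anosov. By Lemma~\ref{lem:invariant}, the class $w_k$ is constant on each component of $\mathcal A_\Theta$. By Theorem~\ref{B}, it takes all values in $H^1(S;\Z)$.

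The largest integer dividing a nonzero class is preserved by automorphisms of $\Gamma$. So by Lemma~\ref{lem:invariant}(3), components whose classes have different divisibility lie in different orbits of the mapping class group. A component with nonzero class contains no representation conjugate into $\SL_d(\R)$. This excludes Fuchsian representations, since every finite dimensional complex representation of $\SL_2(\R)$ is conjugate to a real one. \qed

\subsection{Proof of Corollaries~\ref{C} and~\ref{D}}

\begin{proof}[Proof of Corollary~\ref{C}]
By Theorem~\ref{B} it suffices to show that $w_1(\rho)=0$ for every Anosov representation $\rho:\Gamma\to\SL_3(\C)$ which is not Zariski dense. Let $H$ be the identity component of the real Zariski closure of its image. The group $\Gamma'=\rho^{-1}(H)$ has finite index in $\Gamma$. It acts minimally on $\partial\HH$, and the fixed points of its nontrivial elements are dense.

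Suppose that $H$ preserves a complex plane $W$. For $1\neq\gamma\in\Gamma'$, the eigenvalues of $\rho(\gamma)$ have distinct moduli, so $W$ contains the attracting or the repelling eigenline. By minimality, $\xi^1(x)\subset W$ for all $x$. The matrix $(\Delta(x_i,x_j))_{1\leq i,j\leq3}$ is then singular. Its diagonal vanishes, so expanding the determinant gives $T_1=-1$. The case of an invariant line is dual.

Otherwise $H$ is irreducible. Its Lie algebra is then semisimple, with complex span conjugate to $\mathfrak{so}_3(\C)$ or equal to $\mathfrak{sl}_3(\C)$. As $H$ is noncompact and proper, it is conjugate into ${\rm SO}_3(\C)$, $\SL_3(\R)$ or ${\rm SU}(2,1)$. In the second case $T_1$ is real. In the other two cases, $\xi^1(x)$ is isotropic and $\xi^2(x)$ is its orthogonal, since this holds at attracting fixed points. For ${\rm SO}_3(\C)$ this gives $T_1=1$.

For ${\rm SU}(2,1)$ it gives $T_1=h/\bar h$, where $h=\langle v_1,v_2\rangle\langle v_2,v_3\rangle\langle v_3,v_1\rangle\neq0$ and $v_i$ spans $\xi^1(x_i)$. The Gram determinant of the $v_i$ equals $2\,{\rm Re}\,h$, and it is nonpositive because the signature is $(2,1)$. So $h$ has a continuous argument in $[\frac\pi2,\frac{3\pi}2]$, which depends only on the triple and is $\Gamma'$-invariant.

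In all cases $T_1$ has a $\Gamma'$-invariant logarithm. Hence $w_1(\rho)$ vanishes on $\Gamma'$, and therefore on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
For $\alpha\in H^1(S;\Z)$ let $\rho_\alpha:\Gamma\to\SL_3(\C)$ be given by Theorem~\ref{B}. Let $\varrho_\alpha$ be the representation on $\R^N=\C^3\oplus\R^{N-6}$ which is trivial on the second summand. For $A\in\SL_3(\C)$, the quotient of the third by the second singular value on $\R^N$ is $\max(\mu_2(A),1)/\mu_1(A)$, and $\mu_1^3\geq\mu_1/\mu_2$. Hence $\varrho_\alpha$ is $2$-Anosov. Its boundary maps are the complex line and the complex plane of $\rho_\alpha$, the latter enlarged by $\R^{N-6}$.

For any $2$-Anosov representation into $\SL_N(\R)$ and $x\neq y$, the projection $\pi_{xy}:\xi^2(x)\to\R^N/\xi^{N-2}(y)$ is an isomorphism. The planes $\xi^2(x)$, for $(x,y,y')\in X$, descend to a plane bundle over $T^1S$, with the automorphism
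\[M(x,y,y')=\pi_{xy'}^{-1}\,\pi_{yy'}\,\pi_{yx}^{-1}\,\pi_{y'x}\,\pi_{y'y}^{-1}\,\pi_{xy}.\]
For $\varrho_\alpha$ the bundle is a complex line bundle, and $M$ is multiplication by the triple ratio $T_1$ of $\rho_\alpha$.

The $2$-Anosov representations form an open subset of a real algebraic set, so their components are path connected. A path from $\varrho_\alpha$ to $\varrho_{\alpha'}$ gives a plane bundle over $T^1S\times[0,1]$ with an automorphism $M$. The bundle is orientable and $\det M>0$, because this holds at time $0$. Choose an orientation, and a metric which is Hermitian at both ends. The orthogonal factor in the polar decomposition of $M$ is a rotation. Its angle is a homotopy between $\pm\arg T_1$ for $\rho_\alpha$ and $\pm\arg T_1$ for $\rho_{\alpha'}$, as maps from $T^1S$ to the circle. Therefore $\alpha'=\pm\alpha$, and the representations $\varrho_\alpha$ meet infinitely many components.
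\end{proof}

\end{document}
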